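\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\mca}{\mathcal{A}}
\newcommand{\mcb}{\mathcal{B}}
\newcommand{\mcd}{\mathcal{D}}
\newcommand{\mce}{\mathcal{E}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\mcr}{\mathcal{R}}
\newcommand{\mct}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dft}{def}

\title[]{A Killip--Simon Theorem for the Bergman Shift Operator}
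\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all compactly supported measures in the plane whose Bergman shift is a Hilbert--Schmidt perturbation of the Toeplitz matrix of a given smooth Jordan domain. More generally, we characterize Hilbert--Schmidt approach to the isospectral torus of a finite union of such domains. The conditions are a Lieb--Thirring bound on the exterior mass points and area integrability of the logarithm of the Christoffel function. This gives a planar counterpart of theorems of Killip--Simon, Damanik--Killip--Simon, and Yuditskii. As a special case we obtain a Hilbert--Schmidt Magic Formula for polynomial lemniscates.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $\mu$ is a probability measure with compact and infinite support in $\bbC$. We write $\varphi_n=\kappa_nz^n+\cdots$, with $\kappa_n>0$, for its orthonormal polynomials, and $\mcp_n$ for the polynomials of degree at most $n$. Multiplication by $z$ on the closure of the polynomials in $L^2(\mu)$ is the \textit{Bergman shift operator}. Its matrix
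\[
M_{kn}=\langle z\varphi_n,\varphi_k\rangle,\qquad k,n\geq0,
\]
vanishes for $k>n+1$ and has subdiagonal entries $a_n=\kappa_n/\kappa_{n+1}$. We denote the right shift on $\ell^2$ by $\mcr$.

A central aim of the spectral theory of orthogonal polynomials is to find properties of $M$ that are equivalent to properties of $\mu$. The oldest result of this kind is the theorem of Szeg\H{o} and Verblunsky \cite{OPUC}. For $\mu$ on the unit circle, it says that $M-\mcr$ is Hilbert--Schmidt exactly when $\log\mu'$ is integrable. On the real line the corresponding result is the following.

\begin{theorem}[Killip $\&$ Simon, \cite{KS}]\label{KSthm}
Let $\supp\mu\subseteq\bbR$. Then $M-(\mcr+\mcr^*)$ is Hilbert--Schmidt if and only if $\supp\mu\setminus[-2,2]$ is a countable set $\{x_j\}$ with $\sum(|x_j|-2)^{3/2}<\infty$, and $\int_{-2}^2\sqrt{4-x^2}\,\log\mu'(x)\,dx>-\infty$.
\end{theorem}

For several intervals, the single limiting matrix must be replaced by an isospectral torus. Theorem \ref{KSthm} was extended to periodic tori by Damanik, Killip, and Simon \cite{DKS}, through their Magic Formula, and to all finite gap sets by Yuditskii \cite{Yud}.

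All of these results rest on a recurrence relation, which is not available for general measures in the plane. There, asymptotics have been derived from hypotheses on $\mu$: for Szeg\H{o} weights on curves, possibly with added mass \cite{KK,NVY,Widom}, and for measures of area type \cite{BS,Islands,SSST}. Saff and Stylianopoulos \cite{Shift} showed that the diagonals of $M$ converge for area measure on a piecewise analytic Jordan domain without cusps. The meaning of such convergence is studied in \cite{EGST,SimHess}. The equivalence closest to our subject is the following one.

\begin{theorem}[Simanek, \cite{Lem}]\label{Simthm}
Let $P$ be a monic polynomial of degree $q\geq1$ and let $r>0$. Then $(P(M)-r\mcr^q)\mcr^n\to0$ strongly if and only if $\kappa_n/\kappa_{n+q}\to r$ and all weak limit points of $|\varphi_n|^2d\mu$ are carried by $\{|P|=r\}$.
\end{theorem}

Both sides of this equivalence are still asymptotic statements about the polynomials $\varphi_n$. Our goal is a planar theorem of the same type as Theorem \ref{KSthm}. A simple example shows that it cannot be phrased in terms of densities.

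\vspace{2mm}

\noindent\textbf{Example.} For each $k\geq1$, spread mass $2^{-k}$ uniformly on the circle $|z|=1-2^{-k}$. Then $M$ is a weighted shift with $1-a_n=O(1/n)$, so $M-\mcr$ is Hilbert--Schmidt. Yet $\mu$ is singular with respect to area and gives no mass to the unit circle.

\vspace{2mm}

The correct substitute for the density is the \textit{Christoffel function}
\[
\lambda(z;\mu)=\inf\left\{\int|Q|^2d\mu:\ Q\mbox{ a polynomial},\ Q(z)=1\right\}.
\]

Let $G=G_1\cup\cdots\cup G_p$ be a union of Jordan domains with disjoint closures, whose boundaries $\Gamma_i$ are of class $C^{1,\alpha}$ for some $\alpha\in(0,1)$. Put $\Gamma=\partial G$, $\Omega=\overline{\bbC}\setminus\overline G$, and $d(z)=\dist(z,\Gamma)$. Let $\omega$ be the equilibrium measure of $\Gamma$ and $dA$ area measure.

The limiting matrices are built from the extremal functions of Widom \cite{Widom}. For $n\in\bbZ$, let $\mca_n$ consist of the functions in $C^{1,\alpha}(\Gamma)$ that extend holomorphically to $\Omega\setminus\{\infty\}$ and are $O(z^n)$ at infinity. Let $\mch_n$ be the closure of $\mca_n$ in $L^2(\omega)$. For a positive continuous weight $w$ on $\Gamma$, let $u_n^w\in\mch_n$ be the unit vector of $L^2(w\,d\omega)$ that is orthogonal to $\mch_{n-1}$ and has a positive coefficient of $z^n$.

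We identify $\sigma\in\bbR^p$ with the function equal to $\sigma_i$ on $\Gamma_i$, and write $u_n^\sigma$ when $w=e^\sigma$. The functions $v_n^\sigma=e^{\sigma/2}u_n^\sigma$ form an orthonormal basis of $L^2(\omega)$. The two-sided Hessenberg matrices
\[
X(\sigma)_{kn}=\int z\,v_n^\sigma\,\overline{v_k^\sigma}\,d\omega,\qquad k,n\in\bbZ,
\]
are normal with spectrum $\Gamma$. They make up the \textit{isospectral torus} of $G$, which has dimension $p-1$. We call a sequence $s=(s_n)_{n\geq0}$ in $\bbR^p$ \textit{slowly varying} if $\sum|s_{n+1}-s_n|^2<\infty$, and we then put
\[
X[s]_{kn}=\int z\,v_n^{s_n}\,\overline{v_k^{s_k}}\,d\omega,\qquad k,n\geq0.
\]
This matrix drifts along the torus with square summable speed. Our main result assumes no relation between $\mu$ and $G$.

\begin{theorem}\label{main}
Let $\mu$ be any probability measure with compact and infinite support in $\bbC$. The matrix $M-X[s]$ is Hilbert--Schmidt for some slowly varying $s$ if and only if both of the following hold:
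\begin{itemize}
\item[i)] $\supp\mu\setminus\overline G$ is a countable (possibly finite or empty) set $\{z_j\}$ with
\[
\sum_j d(z_j)^2<\infty;
\]
\item[ii)] $\displaystyle\int_G\log\lambda(z;\mu)\,dA(z)>-\infty$.
\end{itemize}
\end{theorem}

\noindent\textit{Remark.} In particular, (i) and (ii) imply that every right limit of $M$ lies on the isospectral torus; see (\ref{shift}) and (\ref{lip}).

\vspace{2mm}

\noindent\textit{Remark.} We do not treat arcs or corners. Thus Theorem \ref{main} contains the Szeg\H{o}--Verblunsky equivalence, but not Theorem \ref{KSthm}.

\vspace{2mm}

When $G$ is connected, the torus is a single point.

\begin{corollary}\label{toep}
Let $p=1$ and let $\psi(\zeta)=\sum_{j\leq1}\psi_j\zeta^j$, with $\psi_1>0$, map $\{|\zeta|>1\}$ conformally onto $\Omega$. Put $\psi_j=0$ for $j>1$. Then
\[
\sum_{k,n\geq0}|M_{kn}-\psi_{k-n}|^2<\infty
\]
if and only if \textup{(i)} and \textup{(ii)} hold.
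\end{corollary}

\begin{proof}
Here $v_n^\sigma(\psi(\zeta))=\zeta^n$ for every $\sigma$, so $X[s]_{kn}=\psi_{k-n}$.
\end{proof}

For lemniscates the torus can be eliminated from the statement. The result is the Hilbert--Schmidt form of Theorem \ref{Simthm}.

\begin{corollary}\label{magic}
Let $P$ be a monic polynomial of degree $q\geq1$ and let $r>0$. Suppose $P$ has no critical point on $\{|P|=r\}$, and let $G=\{|P|<r\}$. Then $P(M)-r\mcr^q$ is Hilbert--Schmidt if and only if \textup{(i)} and \textup{(ii)} hold.
\end{corollary}

Condition (ii) can be checked on each component separately, and it covers boundary and area measures alike.

\begin{theorem}\label{app}
Suppose $\mu$ satisfies \textup{(i)}. Let $w_\Gamma$ and $w_A$ be its densities with respect to arc length on $\Gamma$ and to area. Then $\log\lambda(\cdot\,;\mu)$ is integrable over $G_i$ in each of the following cases:
\begin{itemize}
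\item[a)] $\int_{\Gamma_i}\log w_\Gamma\,|dz|>-\infty$;
\item[b)] $\int_{G_i\setminus L}\log w_A\,dA>-\infty$ for some compact $L\subset G_i$.
\end{itemize}
If $\mu(G_i)=0$, then \textup{(a)} is also necessary.
\end{theorem}

We prove Theorem \ref{app} first, in Section \ref{proofapp}, and give examples in Section \ref{eg}. Section \ref{torus} shows that the isospectral torus is cut out, without degeneracy, by finitely many equations. Section \ref{equiv} contains the proof of Theorem \ref{main}. Its central point is that (i) and (ii) force multiplication by a function holomorphic in $\Omega$ to be triangular up to a Hilbert--Schmidt error. This fact takes over the role of the recurrence relation.

\section{Proof of Theorem \ref{app}}\label{proofapp}

Put
\[
K_n(z,y)=\sum_{j=0}^n\varphi_j(z)\overline{\varphi_j(y)},\qquad K_n(z)=K_n(z,z),\qquad k_{n,y}=\frac{K_n(\cdot,y)}{\sqrt{K_n(y)}}.
\]
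Then $\|k_{n,y}\|=1$ and $|k_{n,y}|^2\leq K_n$. The functions $\log K_n$ are nonnegative and subharmonic, and $K_n$ increases to $K=1/\lambda$.

For $z\in G$ and $0<\delta<1$, let $\av_\delta u(z)$ be the area mean of $u$ over the disk $D(z,\delta d(z))$. If $y$ lies in this disk, then $(1-\delta)d(z)\leq d(y)\leq(1+\delta)d(z)$. Fubini's theorem therefore gives
\begin{equation}\label{fub}
\int_G\av_\delta u\,dA\leq\left(\frac{1+\delta}{1-\delta}\right)^2\int_Gu\,dA,\qquad u\geq0.
\end{equation}

Let $\Psi_i$ be any conformal map of $G_i$ onto the unit disk $\bbD$. It is bi-Lipschitz on $\overline{G_i}$ by Kellogg's theorem \cite[Chapter II]{GM}. Let $\nu_i$ be the image under $\Psi_i$ of the restriction of $\mu$ to $\overline{G_i}$.

\begin{lemma}\label{local}
Suppose $\supp\mu$ has no limit point in $\Omega$. Then $\lambda(z;\mu)=\mu(\{z\})$ for $z\in\Omega\cap\supp\mu$, and $\lambda(z;\mu)=\lambda(\Psi_i(z);\nu_i)$ for $z\in\overline{G_i}$.
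\end{lemma}

\begin{proof}
The compact set $E=\overline G\cup\supp\mu$ has connected complement. By Runge's theorem, the indicator of a relatively open and closed set $U\subseteq E$ is a uniform limit of polynomials on $E$. Hence $\lambda(z;\mu)\leq\int_U|Q|^2d\mu$ whenever $z\in U$ and $Q(z)=1$. Taking $U=\{z\}$ gives the first claim. Letting $U$ decrease to $\overline{G_i}$ gives $\lambda(z;\mu)=\lambda(z;\mu|_{\overline{G_i}})$ on $\overline{G_i}$. By Mergelyan's theorem, this last infimum may be taken over all functions continuous on $\overline{G_i}$ and holomorphic in $G_i$, so it is conformally invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{app}]
For a measure $\nu$ on the unit circle, Szeg\H{o}'s theorem \cite[Chapter 2]{OPUC} states that $\log\lambda(z;\nu)-\log(1-|z|^2)$ is the Poisson integral of $\log\nu'$. So $\log\lambda(\cdot\,;\nu)$ is integrable over $\bbD$ exactly when $\log\nu'$ is integrable over the circle. Since $\lambda$ increases with the measure, Lemma \ref{local} gives both assertions about (a).

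Assume (b). Let $z\in G_i$ be so close to $\Gamma_i$ that $D=D(z,d(z)/2)$ misses $L$. If $Q(z)=1$, then Jensen's inequality and the subharmonicity of $\log|Q|$ give
\[
\int|Q|^2d\mu\geq\int_D|Q|^2w_A\,dA\geq\frac{\pi d(z)^2}{4}\exp\left(\av_{1/2}\log w_A(z)\right).
\]
By (\ref{fub}), $\log K$ is integrable on a collar along $\Gamma_i$. It is also locally bounded there, so it is bounded on the rest of $G_i$ by the maximum principle.
\end{proof}

\section{Further Examples}\label{eg}

Multiplying $\mu$ by a constant does not change $M$, so in this section we do not normalize.

\vspace{2mm}

\noindent\textbf{Example.} On each component of $G$ choose either area measure or arc length on the boundary, and then add an arbitrary finite positive measure on $\overline G$. Condition (ii) holds by Theorem \ref{app}. If $G$ is connected, it follows that $M$ is a Toeplitz matrix plus a Hilbert--Schmidt matrix. If $G$ is the lemniscate of Corollary \ref{magic}, then
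\[
\sum_{n=0}^\infty\|P\varphi_n-r\varphi_{n+q}\|_{L^2(\mu)}^2<\infty.
\]
More generally, the class described by Theorem \ref{main} is closed under adding any finite positive measure on $\overline G$, which is not apparent from the matrix side.

\vspace{2mm}

\noindent\textbf{Example.} To arc length on the unit circle, add positive summable masses at the points $1+j^{-\beta}$, $j\geq1$, where $\beta>0$. Whatever the masses are, $M-\mcr$ is Hilbert--Schmidt if and only if $\beta>1/2$. The Blaschke condition, which is imposed in \cite{NVY}, would require $\beta>1$.

\vspace{2mm}

\noindent\textbf{Example.} Let $d\mu=\exp(-(1-|z|)^{-\beta})\,dA$ on $\bbD$, where $\beta>0$. The conditions of Theorem \ref{Simthm} hold for every $\beta$, with $P(z)=z$ and $r=1$. If $\beta<1$, then (ii) holds by Theorem \ref{app}. If $\beta\geq1$, then $\|z^n\|^2\leq\pi e^{-2\sqrt{2n}}$. Using $K(z)\geq|z|^{2n}/\|z^n\|^2$, with $n$ close to $(1-|z|)^{-2}$, we get $\log K(z)\geq c(1-|z|)^{-1}-C$ for some $c>0$. Thus $M-\mcr$ is Hilbert--Schmidt precisely when $\beta<1$.

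\section{The Isospectral Torus}\label{torus}

For bounded operators, $A\equiv B$ means that $A-B$ is Hilbert--Schmidt. For sequences in a normed space, $x_n\approx y_n$ means that $\sum\|x_n-y_n\|^2<\infty$. A function and the operator of multiplication by it are denoted by the same letter.

We begin with a variant of results of Weiss \cite{Weiss} and Kittaneh \cite{Kit}. The discretization in the proof goes back to Voiculescu \cite{Voi}.

\begin{lemma}\label{calc}
Let $\mu_1,\mu_2$ be finite compactly supported measures in $\bbC$, and let $J:L^2(\mu_2)\to L^2(\mu_1)$ be bounded. Let $f_0,\ldots,f_l$ be Lipschitz on $\supp\mu_1$ and $g_0,\ldots,g_l$ Lipschitz on $\supp\mu_2$, and suppose that
\[
|f_0(t)-g_0(x)|\leq C\sum_{i=1}^l|f_i(t)-g_i(x)|,\qquad t\in\supp\mu_1,\ x\in\supp\mu_2.
\]
If $f_iJ\equiv Jg_i$ for $1\leq i\leq l$, then $f_0J\equiv Jg_0$.
\end{lemma}

\begin{proof}
Partition the plane into squares of side $\epsilon$. Let $E_1,E_2$ be the corresponding conditional expectations in $L^2(\mu_1),L^2(\mu_2)$. They have rank $O(\epsilon^{-2})$ and tend strongly to the identity. In each square meeting the relevant support, choose a point of that support. Let $f_i^\epsilon,g_i^\epsilon$ be the step functions given by the values at these points.

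The operator $Y_i=E_1(f_i^\epsilon J-Jg_i^\epsilon)E_2$ differs from $E_1(f_iJ-Jg_i)E_2$ by an operator of norm $O(\epsilon)$ and rank $O(\epsilon^{-2})$, hence of bounded Hilbert--Schmidt norm. So $\|Y_i\|_2=O(1)$ for $i\geq1$. In the bases of normalized indicators of squares, the entries of $Y_i$ are those of $E_1JE_2$ multiplied by $f_i(t)-g_i(x)$, where $t$ and $x$ are the chosen points. Thus $\|Y_0\|_2=O(1)$, and we let $\epsilon\to0$.
\end{proof}

By Koebe's theorem, some conformal map $z+O(1)$ takes $\Omega$ onto a domain bounded by circles. By Kellogg's theorem it is a $C^{1,\alpha}$ diffeomorphism up to the boundary. It preserves $\omega$, the spaces $\mca_n$, and leading coefficients. \textit{For the rest of this section we may therefore assume that $\Gamma$ consists of circles.} In particular, by Privalov's theorem, the harmonic extension to $\Omega$ of a function in $C^{1,\alpha}(\Gamma)$ is $C^{1,\alpha}$ up to the boundary.

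Fix $y\in G$. We use three classical facts; for the last two see \cite[Chapter 4]{Fisher}.

\begin{itemize}
\item[(F1)] If $g$ is real-analytic on $\Gamma$, then its uniform distance from $\mca_k$ is $O(\theta^k)$ for $k\geq0$, with some $\theta<1$. Indeed, $g$ is the sum of an element of $\mca_{-1}$ and a function holomorphic near $\overline G$, and the latter is approximated by polynomials at a geometric rate.
\item[(F2)] (F. and M. Riesz) A measure on $\Gamma$ that annihilates $\mca_{-m-1}$ has the form $g\,dz$, where $g$ is holomorphic in $\Omega\setminus\{\infty\}$, of class $H^1$ near $\Gamma$, and $O(z^{m-1})$ at infinity.
\item[(F3)] The conjugate periods around $\Gamma_1,\ldots,\Gamma_p$ of the harmonic extension of $\sigma\in\bbR^p$ fill out the hyperplane of vectors with sum zero.
\end{itemize}

The coefficient of $z^n$ in $f\in\mca_n$ is $\int f\,(z-y)^{-n}d\omega$, so $\mch_{n-1}$ has codimension one in $\mch_n$. By (F1), $\bigcup\mch_n$ is dense. Also $\bigcap\mch_n=\{0\}$, because $\int fg\,d\omega=0$ for $f\in\mch_{-k-1}$ and $g\in\mca_k$. Hence $(u_n^w)_{n\in\bbZ}$ is an orthonormal basis of $L^2(w\,d\omega)$. Fact (F2) applies to $\overline{u_n^w}\,w\,\omega$ with $m=-n$. If $w$ is real-analytic, reflection then shows that $u_n^w$ is real-analytic too.

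Let $\Lambda$ be the group of those $\sigma$ for which $e^\sigma=|F|^2$ on $\Gamma$, with $F$ holomorphic and zero-free on $\overline\Omega$. By (F3), $\bbR^p/\Lambda$ is a torus of dimension $p-1$. Moreover, every positive real-analytic weight can be written as $w=|F|^2e^\sigma$, with $F$ holomorphic and zero-free on $\overline\Omega$ and $F(\infty)>0$. The class $[w]$ of $\sigma$ in $\bbR^p/\Lambda$ is unique, and it is a Lipschitz function of $\log w$ in the uniform norm. Since $u_n^w=u_n^\sigma/F$, the measures
\[
\eta_{jk}(\sigma):=v_j^\sigma\,\overline{v_k^\sigma}\,\omega=u_j^w\,\overline{u_k^w}\,w\,\omega
\]
depend only on this class.

Factor $|z-y|^2=|F|^2e^\tau$ in this way. Then $u_{n+1}^\sigma=(z-y)F^{-1}u_n^{\sigma+\tau}$, so
\begin{equation}\label{shift}
\eta_{j+1,k+1}(\sigma)=\eta_{jk}(\sigma+\tau).
\end{equation}

Finally, let $\mcb=\{f:f,\bar f\in\mca_p\}$. The Schottky double of $\Omega$ has genus $p-1$. The space $\mcb$ contains all meromorphic functions on the double whose only poles, of order at most $p$, are at $\infty$ and its mirror image. A divisor of degree $2p$ on a surface of this genus is very ample. Hence there are $f_1,\ldots,f_l\in\mcb$ with
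\begin{equation}\label{embed}
|t-x|\leq C\sum_{i=1}^l|f_i(t)-f_i(x)|,\qquad t,x\in\Gamma.
\end{equation}

\begin{lemma}\label{slow}
Let $s$ be slowly varying. Then $We_n=v_n^{s_n}$ defines a bounded operator $W:\ell^2\to L^2(\omega)$ with $W^*W\equiv1$. The matrices $X_f=W^*fW$ have the following properties.
\begin{itemize}
\item[a)] If $f\in\mca_{-1}$, then $X_f$ is strictly upper triangular up to a Hilbert--Schmidt matrix.
\item[b)] If $f\in\mcb$, then $X_f\equiv B_f$, where $(B_f)_{kn}=\int f\,\eta_{nk}(s_n)$. These entries vanish for $|k-n|>p$.
\item[c)] $fW\equiv WX_f$ and $W^*f\equiv X_fW^*$ for every Lipschitz function $f$ on $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f\in\mca_m$ and $k>n+m$. The integral
\[
\langle fv_n^\sigma,v_k^{\sigma'}\rangle=\int e^{(\sigma-\sigma')/2}\,fu_n^\sigma\,\overline{u_k^{\sigma'}}\,e^{\sigma'}d\omega
\]
does not change if an element of $\mca_{k-n-m-1}$ is subtracted from $e^{(\sigma-\sigma')/2}$. Subtracting $1$, and then applying (F1) to the indicators of the curves $\Gamma_i$, we get
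\begin{equation}\label{decay}
|\langle fv_n^\sigma,v_k^{\sigma'}\rangle|\leq C_f\,\theta^{k-n}|\sigma-\sigma'|e^{|\sigma-\sigma'|}.
\end{equation}
Take $f=1$ and $|\sigma-\sigma'|\leq1$, and expand the unit vector $v_n^\sigma$ in the basis $(v_k^{\sigma'})$. By (\ref{decay}) and symmetry, the terms with $k\neq n$ have total norm $O(|\sigma-\sigma'|)$. The remaining coefficient is within $O(|\sigma-\sigma'|)$ of the positive number $\int u_n^\sigma\overline{u_n^{\sigma'}}e^{\sigma'}d\omega$. Hence, uniformly in $n$,
\begin{equation}\label{lip}
\|v_n^\sigma-v_n^{\sigma'}\|\leq C|\sigma-\sigma'|.
\end{equation}

We have $|s_{n+j}-s_n|\leq C\sqrt j$ and $\sum_n|s_{n+j}-s_n|^2\leq Cj^2$. So the right side of (\ref{decay}), with $\sigma=s_n$ and $\sigma'=s_k$, is square summable over $k\geq n\geq0$. This proves (a). With $f=1$, it also shows that the Gram matrix of $(v_n^{s_n})$ is the identity plus a Hilbert--Schmidt matrix, which gives the assertions about $W$.

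If $f\in\mcb$, then $fv_n^{s_n}$ is a combination of the vectors $v_k^{s_n}$ with $|k-n|\leq p$. By (\ref{lip}), replacing $v_k^{s_n}$ by $v_k^{s_k}$ causes a square summable error. Thus $fW\equiv WB_f$, which gives (b). Since $\mcb$ is closed under conjugation, it also gives $fWW^*\equiv WW^*f$. By (\ref{embed}) and Lemma \ref{calc}, this last relation holds for all Lipschitz $f$. Multiplying it by $W$ on the right, or by $W^*$ on the left, yields (c).
\end{proof}

Next we describe the torus by equations. The use of meromorphic differentials for this purpose is in the spirit of the algebraic theory of difference operators \cite{vMM}. Below, a bar over a space of functions denotes complex conjugation. Let $\mcd_m$ be the space of measures on $\Gamma$ that annihilate $\mca_{-m-1}+\overline{\mca_{m-1}}$. Note that $\eta_{jk}(\sigma)\in\mcd_{j-k}$.

\begin{lemma}\label{dual}
The space $\mcd_m$ is finite dimensional. Its elements have the form $g\,dz$, with $g$ holomorphic on $\overline\Omega\setminus\{\infty\}$ and $O(z^{m-1})$ at infinity. Every linear functional on $C^{1,\alpha}(\Gamma)$ that annihilates $\mca_{-m-1}+\overline{\mca_{m-1}}$ is given by an element of $\mcd_m$.
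\end{lemma}

\begin{proof}
Apply (F2) to $\eta\in\mcd_m$ and to $\bar\eta$. Reflection shows that $g$ continues across $\Gamma$.

Choose $y_i\in G_i$. Solving the Dirichlet problem in $\Omega$, we can write each $f\in C^{1,\alpha}(\Gamma)$ uniquely as
\[
f=F_1+\overline{F_2}+\sum_ic_i\log|z-y_i|,\qquad F_1\in\mca_0,\quad F_2\in\mca_{-1},\quad\sum_ic_i=0.
\]
The numbers $c_i$ and the Taylor coefficients of $F_1$ and $F_2$ at infinity are continuous in the uniform norm of $f$. If a certain finite set of them vanishes, then $f\in\mca_{-m-1}+\overline{\mca_{m-1}}$. A functional annihilating this space is therefore a combination of finitely many fixed measures.
\end{proof}

An \textit{array} is a family $\eta=(\eta_{jk})$ with $\eta_{jk}\in\mcd_{j-k}$ and $\eta_{kj}=\overline{\eta_{jk}}$. Let $\mce_m$ be the finite dimensional real space of arrays indexed by $|j|,|k|\leq m$. Let $\mct_m\subset\mce_m$ be the set of arrays $\eta(\sigma)$, which is compact by (\ref{lip}). We multiply and divide entries as differentials, and measure them by the uniform norm of their densities with respect to $\omega$. The \textit{defect} $\dft_m(\eta)$ is the sum, over all admissible indices, of the quantities
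\begin{equation}\label{defect}
\|\eta_{jk}\eta_{j'k'}-\eta_{jk'}\eta_{j'k}\|,\qquad\left|\int\eta_{jj}-1\right|,\qquad\dist\left(\int z\,\eta_{j,j+1},\,[0,\infty)\right).
\end{equation}
The last integral is unaffected by our change of coordinate, because $\mcd_{-1}$ annihilates $\mca_0$. The defect vanishes on $\mct_m$, where $\int z\,\eta_{j,j+1}$ is strictly positive.

\begin{lemma}\label{exact}
Let $\eta$ be an array indexed by $\bbZ^2$, with $\eta_{00}\geq0$ and $\dft_m(\eta)=0$ for all $m$. Then $\eta=\eta(\sigma)$ for some $\sigma$.
\end{lemma}

\begin{proof}
Since $\int\eta_{00}=1$, the differential $\eta_{00}$ has a simple pole at infinity. Thus $h_j=\eta_{j0}/\eta_{00}$ is meromorphic on $\overline\Omega$ and $O(z^j)$ at infinity. Its finite poles lie among the finitely many zeros of $\eta_{00}$.

Let $B$ be the rational function with $B(\infty)=1$, no pole other than $y$, and the following zeros. At a finite point of $\Omega$, it vanishes to the largest order of a pole of any $h_j$ there. At a point of $\Gamma$, it vanishes to half the order of vanishing of $\eta_{00}$, which is even. Define $u_j=Bh_j$ and $w\omega=\eta_{00}/|B|^2$. Then $w$ is positive and real-analytic, and the vanishing of the minors gives
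\[
\eta_{jk}=u_j\overline{u_k}\,w\,\omega.
\]
In particular $u_j$ is bounded on $\Gamma$, so $u_j\in\mca_j$.

By construction, the $u_j$ have no common zero in $\Omega\setminus\{\infty\}$. Since $\overline{u_k}w\omega=\eta_{jk}/u_j$ for every $j$, this differential is holomorphic on $\overline\Omega\setminus\{\infty\}$. Taking $j=0$ shows that it is $O(z^{-k-1})\,dz$, so it annihilates $\mca_{k-1}$. Hence $u_k=\gamma_ku_k^w$ for some constants $\gamma_k$. The last two conditions in (\ref{defect}) give $|\gamma_k|=1$ and $\gamma_k=\gamma_{k+1}$. Thus $\eta=\eta([w])$.
\end{proof}

For square summability we need a version of this lemma with a linear error bound.

\begin{lemma}\label{rigid}
There is an $m_0$ such that the following hold for each $m\geq m_0$.
\begin{itemize}
\item[a)] The map $\sigma\mapsto\eta(\sigma)$ from $\bbR^p/\Lambda$ to $\mct_m$ has a Lipschitz inverse.
\item[b)] $\dist(\eta,\mct_m)\leq C_m\dft_m(\eta)$ for all $\eta$ in a neighborhood of $\mct_m$ in $\mce_m$.
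\end{itemize}
\end{lemma}

\begin{proof}
Fix $\sigma_0$, put $\varpi=dz/(z-y)$, and define $g$ by $\bar g\,e^{\sigma_0}\omega=\varpi$. Then $g$ is real-analytic and orthogonal to $\mch_{-1}$ in $L^2(e^{\sigma_0}\omega)$, so
\[
1=\sum_{j\leq0}b_ju_j^{\sigma_0},\qquad g=\sum_{k\geq0}c_ku_k^{\sigma_0}.
\]
The $c_k$ decay geometrically by (F1). So do the $b_j$, because $\overline{b_j}=\int u_j^{\sigma_0}(e^{\sigma_0}-f)\,d\omega$ for all $f\in\mca_{-j-1}$. The functions $u_j^{\sigma_0}$ are uniformly bounded, since the $\eta_{jj}(\sigma_0)$ are probability measures in the finite dimensional space $\mcd_0$. Both series therefore converge uniformly.

Replace $b$ and $c$ by long finite sections. Write $\eta_{bk}=\sum_jb_j\eta_{jk}$ and $\eta_{jc}=\sum_k\overline{c_k}\,\eta_{jk}$, and define $\eta_{bb}$ and $\eta_{bc}$ in the same way. If the sections are long enough, $\eta(\sigma_0)$ satisfies
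\begin{equation}\label{chart}
w:=\eta_{bb}/\omega>0\quad\mbox{and}\quad|\eta_{bc}/\varpi-1|<1\qquad\mbox{on }\Gamma.
\end{equation}
These conditions are open, so finitely many pairs $(b,c)$ suffice for the whole torus. Let $m_0$ bound all the indices that occur in them. By compactness, it is enough to prove the estimates locally uniformly on the set defined by (\ref{chart}). On this set $\eta_{bc}/\varpi$ belongs to $\mca_0$, and by the maximum principle it has no zero in $\overline\Omega$.

Suppose $\eta=\eta(\sigma)$ satisfies (\ref{chart}). Put $h=\sum b_ju_j^\sigma$ and $h_*=\sum c_ku_k^\sigma$. Then $\eta_{bc}/\varpi$ is the product of $h$ and $\overline{h_*}e^\sigma\omega/\varpi$, and both factors are holomorphic on $\overline\Omega$. So $h$ is zero-free. Since $w=|h|^2e^\sigma$, the class of $\sigma$ is $[\eta_{bb}/\omega]$. This is a locally Lipschitz function of $\eta$, which proves (a).

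Now let $\eta\in\mce_m$ be any array satisfying (\ref{chart}), and put $\epsilon=\dft_m(\eta)$. The function $u_j=\eta_{jc}/\eta_{bc}$ belongs to $\mca_j$. The bound on the minors gives
\[
u_j\,\eta_{bk}=\eta_{jk}+O(\epsilon).
\]
Summing against $\overline{b_k}$ and conjugating yields the first of the relations
\[
\overline{u_k}\,w\,\omega=\eta_{bk}+O(\epsilon),\qquad u_j\overline{u_k}\,w\,\omega=\eta_{jk}+O(\epsilon),
\]
and the second follows from it. Since $b_j=0$ for $j>0$, the measure $\eta_{bk}$ annihilates $\mca_{k-1}$. The first relation therefore shows that $u_k=\gamma_ku_k^w+O(\epsilon)$ in $L^2$, for some constants $\gamma_k$. The second then gives
\[
\eta_{jk}=\gamma_j\overline{\gamma_k}\,\eta_{jk}([w])+O(\epsilon)
\]
in total variation, and hence in every norm on $\mcd_{j-k}$. The last two quantities in (\ref{defect}) force $|\gamma_j|^2=1+O(\epsilon)$ and $\gamma_j\overline{\gamma_{j+1}}=1+O(\epsilon)$. Thus $\eta=\eta([w])+O(\epsilon)$, which is (b).
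\end{proof}

\section{Proof of the Main Theorem}\label{equiv}

We return to the original coordinate. Let $V:\ell^2\to L^2(\mu)$ be the isometry $Ve_n=\varphi_n$, so that $zV=VM$. The condition
\begin{equation}\label{conc}
\sum_{n=0}^\infty\int d(z)^2|\varphi_n(z)|^2\,d\mu(z)<\infty
\end{equation}
says that $d\cdot V\equiv0$. Lipschitz functions on $\Gamma$ will be extended to Lipschitz functions on $\bbC$. Under (\ref{conc}), the choice of extension changes $fV$ only by a Hilbert--Schmidt operator.

Let $\mcf_m$ be the class of Lipschitz functions $f$ with $\dist(f\varphi_n,\mcp_{n+m})\approx0$. Equivalently, $fV\equiv VB$ for a bounded matrix $B$ with $B_{kn}=0$ for $k>n+m$. The second description shows that $\mcf_m\mcf_{m'}\subseteq\mcf_{m+m'}$.

\begin{prop}\label{suff}
If \textup{(i)} and \textup{(ii)} hold, then so does \textup{(\ref{conc})}, and $\mca_m\subseteq\mcf_m$ for every $m\in\bbZ$.
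\end{prop}

\begin{proof}
Since $K(z_j)\mu(\{z_j\})\leq1$, the exterior points contribute at most $\sum d(z_j)^2$ to (\ref{conc}).

For $y\in G$, let $L$ be the supremum of $K$ on $D(y,d(y)/2)$. By subharmonicity, $\log L\leq C\av_{3/4}\log K(y)$. Choose an orthonormal basis $Q_0,\ldots,Q_n$ of $\mcp_n$ such that $Q_j$ vanishes to order $j$ at $y$. Then $\sum|Q_j|^2=K_n$, and the Schwarz lemma gives $|Q_j|^2\leq16^{-j}L$ on $D(y,d(y)/8)$. Letting $n\to\infty$, we obtain
\[
\int_{D(y,d(y)/8)}K\,d\mu\leq\sum_{j\geq0}\min(1,16^{-j}L)\leq C\left(1+\av_{3/4}\log K(y)\right).
\]
Integrate this over $y\in G$. The right side has a finite integral by (\ref{fub}) and (ii). A point $z\in G$ lies in $D(y,d(y)/8)$ whenever $|y-z|<d(z)/9$. So the integral of the left side dominates a multiple of $\int_Gd^2K\,d\mu$. This proves (\ref{conc}).

For $y\in G$ we have $z-y\in\mcf_1$ and $(z-y)^{-1}\in\mca_{-1}$. By taking products, it is therefore enough to show that $\mca_{-1}\subseteq\mcf_{-1}$. Let $f\in\mca_{-1}$. By Whitney's theorem, $f$ extends from $\overline\Omega$ to a $C^{1,\alpha}$ function on the plane. Then
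\[
f(t)=\int_G\frac{\rho(y)}{t-y}\,dA(y),\qquad\rho=\frac1\pi\bar\partial f,\qquad|\rho|\leq Cd^\alpha.
\]
Put $\beta_n=\varphi_n/\sqrt{K_n}$. For $n\geq1$ we have $|\beta_n|^2=1-K_{n-1}/K_n\leq\log(K_n/K_{n-1})$. Hence
\begin{equation}\label{verb}
\sum_{n\geq0}|\beta_n(y)|^2\leq1+\log K(y)\leq Cd(y)^{-2},\qquad y\in G,
\end{equation}
where the last inequality follows from (ii) and subharmonicity. The polynomial $\varphi_n-\beta_n(y)k_{n,y}$ vanishes at $y$. Therefore $f\varphi_n$ differs by an element of $\mcp_{n-1}$ from
\[
E_n(t)=\int_G\rho(y)\beta_n(y)\frac{k_{n,y}(t)}{t-y}\,dA(y).
\]
We must show that $\sum\|E_n\|^2<\infty$.

Choose $c>0$ with $cd^2\leq d/2$ on $G$. Write $E_n=E_n'+E_n''$, where $E_n'$ comes from the region $|t-y|\geq cd(y)^2$. In that region, $|\rho(y)|^2\leq C|t-y|^\alpha$. Let $g$ be a unit vector in $L^2(\mu)$. Applying the Cauchy--Schwarz inequality first in $t$ and then in $y$, we find
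\begin{align*}
|\langle E_n',g\rangle|&\leq C\int_G|\beta_n(y)|\left(\int\frac{|g(t)|^2\,d\mu(t)}{|t-y|^{2-\alpha}}\right)^{1/2}dA(y)\\
&\leq C\left(\int_G|\beta_n|^2dA\right)^{1/2}.
\end{align*}
By (\ref{verb}) and (ii), $\sum\|E_n'\|^2<\infty$.

In the remaining region, $t\in G$ and $d(t)$ is comparable to $d(y)$. Minkowski's inequality, (\ref{verb}), and the bound $|k_{n,y}|^2\leq K$ give
\[
\left(\sum_n|E_n''(t)|^2\right)^{1/2}\leq\frac{C\sqrt{K(t)}}{d(t)}\int_{|t-y|<Cd(t)^2}\frac{dA(y)}{|t-y|}\leq Cd(t)\sqrt{K(t)}.
\]
So $\sum\|E_n''\|^2<\infty$ by (\ref{conc}).
\end{proof}

The converse rests on a sum rule for measures on the closed disk.

\begin{lemma}\label{disk}
Suppose $\supp\mu\subseteq\overline\bbD$, $\mu(\{0\})=0$, $K(0)<\infty$, and $(1-|z|^2)V\equiv0$. Then $\log K$ is integrable over $\bbD$.
\end{lemma}

\begin{proof}
We have $1-M^*M=V^*(1-|z|^2)V\equiv0$. Also $M$ is injective, because $\mu(\{0\})=0$. Hence $M^*M$ is invertible. Let $B_N$ be its upper left $N\times N$ corner, that is, the Gram matrix of $z\varphi_0,\ldots,z\varphi_{N-1}$. The Gram determinant of $1,z\varphi_0,\ldots,z\varphi_{N-1}$ equals $\kappa_N^{-2}$. It also equals $\det B_N\cdot\dist(1,z\mcp_{N-1})^2=\det B_N/K_N(0)$. Therefore
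\begin{equation}\label{sumrule}
\tr B_N-N+2\log\kappa_N=\tr(B_N-1-\log B_N)+\log K_N(0).
\end{equation}
The matrices $B_N$ are uniformly bounded below, and the norms $\|B_N-1\|_2$ are bounded. So (\ref{sumrule}) is at most a constant $S$ independent of $N$.

We claim that every nonzero polynomial $Q$ satisfies
\begin{equation}\label{nev}
\frac1\pi\int_\bbD\log|Q|^2dA\leq S+\log\|Q\|_{L^2(\mu)}^2.
\end{equation}
Assume $\|Q\|=1$, and take $N>\deg Q$ and $|\xi|=1$. The zeros $x_j$ of $\varphi_N-\xi Q$ are the eigenvalues of multiplication by $z$ modulo this polynomial. The matrix $A_\xi$ of that map is the $N\times N$ corner of $M$, with $\xi a_{N-1}$ times the coefficient vector of $Q$ added to the last column. For all $x\in\bbC$ we have
\[
\frac1\pi\int_\bbD\log|z-x|^2dA(z)\leq|x|^2-1,
\]
and Schur's inequality gives $\sum|x_j|^2\leq\|A_\xi\|_2^2$. Hence
\[
\frac1\pi\int_\bbD\log|\varphi_N-\xi Q|^2dA\leq2\log\kappa_N+\|A_\xi\|_2^2-N.
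\]
The mean over $\xi$ of $\|A_\xi\|_2^2$ is $\tr B_N$, and the mean of $\log|\varphi_N-\xi Q|$ is at least $\log|Q|$. This proves (\ref{nev}).

It remains to pass from single polynomials to $K$. Let $Q$ be a centered complex Gaussian vector in $\mcp_n$ with covariance operator $\pi^{-1}\int_\bbD\langle\cdot,k_{n,y}\rangle k_{n,y}\,dA(y)$. Then $\|Q\|^2$ has expectation $1$. The expectation of $\log|Q(z)|^2$ is $\log\Sigma(z)$ minus Euler's constant, where
\[
\Sigma(z)=\frac1\pi\int_\bbD\frac{|K_n(z,y)|^2}{K_n(y)}\,dA(y).
\]
Thus (\ref{nev}) and Jensen's inequality give $\pi^{-1}\int_\bbD\log\Sigma\,dA\leq S+1$.

Now restrict the integral defining $\Sigma(z)$ to the disk $D(z,(1-|z|)/10)$. Jensen's inequality and the subharmonicity of $\log|K_n(z,\cdot)|$ yield
\[
\log\Sigma(z)\geq2\log\frac{1-|z|}{10}+2\log K_n(z)-\av_{1/10}\log K_n(z).
\]
Integrate over $\bbD$ and apply (\ref{fub}) with $G=\bbD$. Since $(11/9)^2<2$, we obtain a bound for $\int_\bbD\log K_n\,dA$ that does not depend on $n$.
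\end{proof}

\begin{prop}\label{nec}
Suppose \textup{(\ref{conc})} holds and each $G_i$ contains a point $y_i$ for which the function $(z-y_i)^{-1}$ on $\Gamma$ belongs to $\mcf_{-1}$. Then \textup{(i)} and \textup{(ii)} hold.
\end{prop}

\begin{proof}
For $y\notin\Gamma$, let $h_y$ be a Lipschitz function equal to $(z-y)^{-1}$ on $\Gamma$. By (\ref{conc}),
\begin{equation}\label{left}
V^*h_yV(M-y)=V^*h_y\,(z-y)V\equiv1.
\end{equation}
So $M-y$ has closed range and finite dimensional kernel. The range contains every polynomial vanishing at $y$. Hence it has codimension at most one, and codimension one implies $\lambda(y;\mu)>0$. In particular, $M-y$ is Fredholm.

Since $\Omega$ is connected and $M-y$ is invertible for large $y$, the spectrum of $M$ has no limit point in $\Omega$. The spectrum of a subnormal operator contains that of its minimal normal extension \cite[Chapter II]{Conway}, and the latter spectrum is $\supp\mu$. So Lemma \ref{local} applies and gives $K(z_j)\mu(\{z_j\})=1$ at the exterior points of the support. Now (i) follows from (\ref{conc}).

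An upper triangular Fredholm matrix $U$ has nonnegative index. Indeed, let $U_N$ be its $N\times N$ corner. Truncation maps $\ker U^*$ into $\ker U_N^*$, injectively for large $N$, while $\dim\ker U_N^*=\dim\ker U_N\leq\dim\ker U$.

By hypothesis and (\ref{left}), $B(M-y_i)\equiv1$ for some strictly upper triangular $B$. Taking $U=B\mcr$ gives $\ind B\geq1$, so $\ind(M-y_i)\leq-1$. The index is constant on $G_i$, and hence $\lambda>0$ throughout $G_i$.

Choose $\Psi_i$ so that $\nu_i(\{0\})=0$. By Lemma \ref{local} and (\ref{conc}), the normalized measure $\nu_i$ satisfies the hypotheses of Lemma \ref{disk}. Its support is infinite because $\lambda(0;\nu_i)>0$. Transferring the conclusion back to $G_i$ gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $M-X[s]$ is Hilbert--Schmidt. In the notation of Lemma \ref{slow}, $X[s]=X_z$. The operator $J=VW^*$ satisfies
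\[
zJ=VMW^*\equiv VX_zW^*\equiv Jz.
\]
By Lemma \ref{calc}, $fJ\equiv Jf$ for every Lipschitz $f$. Multiplying by $W$ gives
\begin{equation}\label{inter}
fV\equiv VX_f.
\end{equation}
The choice $f=d$ gives (\ref{conc}), and Lemma \ref{slow}(a) gives $\mca_{-1}\subseteq\mcf_{-1}$. Proposition \ref{nec} now yields (i) and (ii).

Conversely, assume (i) and (ii), so that Proposition \ref{suff} applies. We construct $s$ in three steps.

\vspace{2mm}

\noindent\textit{Step 1: arrays with square summable defect.} Fix a linear Lipschitz extension operator that commutes with conjugation. By Lemma \ref{dual}, the space $\mca_{-m-1}+\overline{\mca_{m-1}}$ has a finite dimensional complement $Z_m$ in $C^{1,\alpha}(\Gamma)$, and $\mcd_m$ is the dual of $Z_m$. We may take $Z_{-m}=\overline{Z_m}$.

For $n+j,n+k\geq0$, let $\eta^n_{jk}\in\mcd_{j-k}$ agree on $Z_{j-k}$ with the functional $f\mapsto\langle f\varphi_{n+j},\varphi_{n+k}\rangle$. Then $\eta^n$ is an array, each entry is bounded in $n$, and $\eta^{n+1}_{jk}=\eta^n_{j+1,k+1}$. If $f\in\mca_{k-j-1}$ or $\bar f\in\mca_{j-k-1}$, then $\langle f\varphi_{n+j},\varphi_{n+k}\rangle\approx0$ by Proposition \ref{suff}. Therefore
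\begin{equation}\label{test}
\langle f\varphi_{n+j},\varphi_{n+k}\rangle\approx\int f\,\eta^n_{jk}\qquad\mbox{for each }f\in C^{1,\alpha}(\Gamma).
\end{equation}

We claim that $\dft_m(\eta^n)\approx0$ for every $m$. For the last two quantities in (\ref{defect}), take $f=1$ and $f=z$ in (\ref{test}). For the minors, fix $y\in G$ and let $h=(z-y)^{-2m}$ on $\Gamma$. By Proposition \ref{suff}, $h\varphi_n\approx Q_n$ for some $Q_n\in\mcp_{n-2m}$. Write $\eta^n_{jk}=g^n_{jk}\,dz$, and let $|x|$ be large and $|j|,|k|\leq m$. Cauchy's formula and (\ref{test}) give
\begin{align*}
\frac{2\pi i\,g^n_{jk}(x)}{(x-y)^{2m}}=\int\frac{h}{x-z}\,\eta^n_{jk}&\approx\left\langle\frac{Q_{n+j}}{x-z},\varphi_{n+k}\right\rangle\\
&=Q_{n+j}(x)\left\langle\frac1{x-z},\varphi_{n+k}\right\rangle.
\end{align*}
The last equality holds because $(Q_{n+j}(z)-Q_{n+j}(x))/(x-z)$ has degree less than $n+k$. The final expression is a matrix in $(j,k)$ of rank at most one. Hence the $2\times2$ minors of the bounded matrices $(g^n_{jk}(x))$ are square summable in $n$. As functions of $x$, these minors lie in a fixed finite dimensional space, on which evaluation at finitely many large $x$ defines a norm. This proves the claim.

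\vspace{2mm}

\noindent\textit{Step 2: choice of $s$.} By (\ref{test}), every entrywise limit point $\eta$ of $(\eta^n)$ has $\eta_{00}\geq0$. By Step 1 and Lemma \ref{exact}, it equals some $\eta(\sigma)$. Thus $\dist(\eta^n,\mct_m)\to0$ for every $m$.

Fix $m>\max(m_0,p)$. Lemma \ref{rigid}(b) provides points $\sigma_n\in\bbR^p/\Lambda$ with $\eta^n\approx\eta(\sigma_n)$ in $\mce_m$. By (\ref{shift}),
\[
\eta(\sigma_{n+1})\approx\eta^{n+1}\approx\eta(\sigma_n+\tau)\qquad\mbox{in }\mce_{m-1}.
\]
So the distances from $\sigma_{n+1}$ to $\sigma_n+\tau$ are square summable, by Lemma \ref{rigid}(a). We can therefore lift $\sigma_n-n\tau$ to a slowly varying sequence $s_n$ in $\bbR^p$, choosing the first few terms arbitrarily. By (\ref{shift}) and (\ref{test}),
\begin{equation}\label{band}
\langle f\varphi_n,\varphi_{n+k}\rangle\approx\int f\,\eta_{n,n+k}(s_n),\qquad|k|\leq p,\quad f\in C^{1,\alpha}(\Gamma).
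\end{equation}

\vspace{2mm}

\noindent\textit{Step 3: from finitely many diagonals to the whole matrix.} Let $f\in\mcb$. Both $f$ and $\bar f$ belong to $\mcf_p$. Hence $fV\equiv V(V^*fV)$, and the entries of $V^*fV$ with $|k-n|>p$ are square summable. By (\ref{band}) and Lemma \ref{slow}(b), $V^*fV\equiv X_f$. For $J=VW^*$, it follows that
\[
fJ\equiv VX_fW^*\equiv Jf,\qquad f\in\mcb.
\]
The relation $fJ\equiv Jf$ also holds for $f=d$, by (\ref{conc}). Apply (\ref{embed}) to $x\in\Gamma$ and a point of $\Gamma$ nearest to $t\in\supp\mu$. This gives
\[
|t-x|\leq C|d(t)-d(x)|+C\sum_{i=1}^l|f_i(t)-f_i(x)|.
\]
Lemma \ref{calc} now shows that $zJ\equiv Jz$. Multiplying by $V^*$ on the left and by $W$ on the right, we conclude that $M\equiv W^*zW=X[s]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{magic}]
The function $P/r$ is unimodular on $\Gamma$, and multiplication by it maps $\mch_n$ onto $\mch_{n+q}$. Hence $Pv_n^\sigma=rv_{n+q}^\sigma$. By (\ref{lip}), $PW\equiv rW\mcr^q$ for every slowly varying $s$. If (i) and (ii) hold, then Theorem \ref{main} and (\ref{inter}) give $P(M)\equiv X_P\equiv r\mcr^q$.

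Conversely, suppose $P(M)\equiv r\mcr^q$. Define $J:L^2(\partial\bbD)\to L^2(\mu)$ by $J\zeta^n=\varphi_n$ for $n\geq0$ and $J\zeta^n=0$ for $n<0$. Then $PJ\equiv J\,r\zeta^q$. Since $P'\neq0$ on $\Gamma$, we have
\[
d(t)\leq C\big||P(t)|-r\big|\leq C|P(t)-r\zeta^q|,\qquad t\in\supp\mu,\quad|\zeta|=1.
\]
So Lemma \ref{calc} gives (\ref{conc}). It also gives $\overline PJ\equiv J\,r\zeta^{-q}$, so that $\overline P\in\mcf_{-q}$. Each $G_i$ contains a zero $y_i$ of $P$, and on $\Gamma$ we have
\[
\frac1{z-y_i}=\frac{P}{z-y_i}\cdot\frac{\overline P}{r^2}\in\mcf_{q-1}\mcf_{-q}\subseteq\mcf_{-1}.
\]
Proposition \ref{nec} completes the proof.
\end{proof}

\end{document}
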